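# Packing Squares into a Square is ∃ℝ-Complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is ∃ℝ-complete to decide whether a list of squares can be packed into a square when arbitrary rotations are allowed. This holds even if the side lengths are integers written in unary and all pieces have almost the same size. Hardness was previously known for convex polygons with at most seven corners, and the case of rectangles was open.

## 1. Introduction

A *packing* places given pieces inside a container by translations and rotations, with pairwise disjoint interiors. The class ∃ℝ consists of the problems that reduce in polynomial time to real solvability of a system of integer polynomial equations and inequalities.

**Previous results.** Abrahamsen, Miltzow and Seiferth [2], using a theorem of Miltzow and Schmiermann [8], proved that packing convex polygons with at most seven corners into a square is strongly ∃ℝ-complete. They identify each piece by a corner with a unique angle. They posed the case of rectangles as an open problem and remarked that their techniques seem not to extend to it. To my knowledge, theirs is the strongest previous result. It is the one recorded in the compendium [9] and quoted in recent work [6].

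For *axis-parallel* squares, packing into a square is strongly NP-complete (Leung, Tam, Wong, Young and Chin [7]). Packing axis-parallel unit squares into a simple polygon is NP-hard (Abrahamsen and Stade [3]).

**New result.**

> **Theorem 1.** Given positive integers $a_1,\dots,a_P,L$, it is ∃ℝ-complete to decide whether squares of sides $a_1,\dots,a_P$ can be packed into a square of side $L$. This remains true if the integers are written in unary and $\max a_i/\min a_i=1+O(P^{-1/2})$.

This strengthens the main theorem of [2] from convex heptagons to nearly congruent squares, and it settles the rectangle problem. It also shows that allowing rotations takes the problem of [7] out of NP, unless NP = ∃ℝ.

Membership in ∃ℝ is routine: quantify over the motions and over a separating line for each pair of pieces. The rest of the paper proves hardness.

**Outline.** Sections 2 and 3 construct squares whose side lengths force them into a prescribed, slightly sheared grid. Section 4 perturbs the sides so that some rows can slide and some squares must tilt. The sliding rows act as variables, and the columns impose nonlinear inequalities on them. Section 5 shows that these inequalities encode ∃ℝ.

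**Borrowed ideas.** Aligning pieces by measuring them along a line comes from [2]. Shrinking variables until only second-order Taylor coefficients matter comes from [8]. We cannot apply the theorem of [8] directly, because our addition constraints are only approximate. The Claim in Section 4.5 is a variant of a standard lemma about a square in a corner [4].

We use two published results.

**Fact A** [1]. The following problem, ETR-INV, is ∃ℝ-complete: decide whether a system of equations of the forms $x=1$, $x+y=z$, $xy=1$ has a solution with all variables in $[1/2,2]$.

**Fact B** (a special case of [5, Theorem 1]). Let a nonempty compact subset of $\mathbb R^N$ be defined by $O(N)$ non-strict inequalities of degree at most two, with bounded integer coefficients. If the minimum of a coordinate on this set is positive, then it is at least $2^{-2^{O(N)}}$.

## 2. A rigid matrix

Rows are numbered upwards and columns from left to right. A *board* consists of four integer sequences, its *walls*:

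- nondecreasing left and right walls $(\ell_i)$ and $(r_i)$, indexed by rows;
- nonincreasing bottom and top walls $(b_j)$ and $(t_j)$, indexed by columns.

A *filling* is an integer matrix $(s_{ij})$ with row sums $r_i-\ell_i$ and column sums $t_j-b_j$. Put

$$X_{ij}=\ell_i+\sum_{j'\le j}s_{ij'},\qquad Y_{ij}=b_j+\sum_{i'\le i}s_{i'j},$$

$$p_{ij}=X_{i+1,j}-X_{ij},\qquad q_{ij}=Y_{ij}-Y_{i,j+1}.$$

The *vertex* $(i,j)$ is where rows $i,i+1$ meet columns $j,j+1$. A filling is *valid* if $p_{ij}q_{ij}\ge0$ at every vertex. It is *rigid* if it is the only valid filling of its board with its multiset of entries.

These definitions have a geometric meaning. For a tiny $\eta>0$, place an axis-parallel square of side $1+\eta s_{ij}$ with its lower left corner at

$$(j-1+\eta X_{i,j-1},\ \ i-1+\eta Y_{i-1,j}).\tag{1}$$

Only diagonal neighbours can overlap. At a vertex, the south-west and north-east squares overlap exactly when $p<0<q$. The other two overlap exactly when $q<0<p$. So the filling is valid exactly when no squares overlap.

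### 2.1 The core

Let $m\equiv3\pmod 4$ be large. Write $5m=4K+3$, and put $n=5m+2$ and $\Lambda=100n^2$. The *core* is a $5m\times5m$ matrix. Row $i=5(I-1)+\iota$, with $1\le\iota\le5$, is *level* $\iota$ of *band* $I$. Define

$$s_{ij}=\Lambda^3j+\Lambda^2I+(\Lambda+\lfloor j/4\rfloor)\,\gamma_j\,(\iota-3),$$

where $\gamma_j=1,1,-2,0$ for $j\equiv1,2,3,0\pmod4$, respectively.

Let $\ell_i=\Lambda^4I$ and $b_j=-\Lambda^4j$, and determine $r_i,t_j$ from the row and column sums. The entries are positive, and any $n$ of them sum to less than $\Lambda^4$. Hence every filling with these entries has $q>0$ everywhere, and has $p>0$ between different bands.

Inside a band, our matrix has $p_{ij}>0$ for $j\equiv1,2$ and $p_{ij}=0$ for $j\equiv3,0\pmod 4$. Thus the walls are monotone as required, and the filling is valid.

The last term of $s_{ij}$ sums to zero over the five levels of a band. So $q_{ij}$ equals $\Lambda^4-\Lambda^3i$ plus a function of $(j,\iota)$. In particular, for $j=4k$ and $\iota\in\{2,4\}$,

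$$q_{i-1,j-1}+q_{ij}=B(k,\iota)-10\Lambda^3I,\tag{2}$$

where the integer $B(k,\iota)$ does not depend on $I$.

**Lemma 2.** The core is rigid.

*Proof.* Each entry has four signed base-$\Lambda$ digits: $j$, $I$, $v=\gamma_j(\iota-3)$ and $\lfloor j/4\rfloor v$. Each has absolute value at most $n$. Therefore any filling with these entries has the prescribed row and column sums digit by digit.

Consider a valid such filling. The first digits in column 1 have the least possible sum, so that column holds its original entries. By induction, so does every column. In the same way, the second digits show that every band holds its original entries.

Fix a band, and let $\mathbf u=(-2,-1,0,1,2)$. The third digits in column $j$ form a permutation $\mathbf v_j$ of $\gamma_j\mathbf u$. Put $\mathbf z_j=\mathbf v_1+\dots+\mathbf v_j$. The row sums give $\mathbf z_{4K+3}=0$.

Since $q>0$, validity gives $p\ge0$. So every vector $\mathbf z_j$ is nondecreasing, because a descent would give $p\le-\Lambda+2n^2<0$.

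The row sums of the fourth digits vanish. Summation by parts gives

$$0=\sum_j\lfloor j/4\rfloor\mathbf v_j=-\sum_{k=0}^{K-1}\mathbf z_{4k+3}.$$

Nondecreasing vectors with sum zero are all constant. The coordinates of each $\mathbf z_j$ sum to zero, so $\mathbf z_{4k+3}=0$ for all $k$.

Also $\mathbf v_{4k}=0$. It follows that $\mathbf v_{4k+1}=\mathbf z_{4k+1}$ and $-\mathbf v_{4k+3}=\mathbf z_{4k+2}$ are nondecreasing. This forces $\mathbf v_{4k+1}=\mathbf u$ and $\mathbf v_{4k+3}=-2\mathbf u$, and then $\mathbf v_{4k+2}=\mathbf u$. ∎

### 2.2 Flattening the walls

Given a rigid filling with positive entries, choose an integer $M$ such that every $b_j+M$ exceeds all entries. Add a row 0 with entries $s_{0j}=b_j+M$. Replace the bottom wall by the constant $-M$, and set $r_0=r_1$ and $\ell_0=r_0-\sum_js_{0j}<\ell_1$.

The old values of $X$ and $Y$ are unchanged. At the new vertices,

$$p_{0j}=\sum_{j'>j}(s_{0j'}-s_{1j'})>0,\qquad q_{0j}=s_{0j}-s_{0,j+1}\ge0,$$

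so the new filling is valid.

It is also rigid. In any valid rearrangement, the sum of row 0 forces that row to hold exactly the new entries. Then $p_{0j}>0$, so $q_{0j}\ge0$, which fixes their order. The remaining rows form a valid filling of the old board.

A counterclockwise quarter turn takes boards to boards and interchanges $p$ and $q$. Starting from the core, do the following four times: make a quarter turn, then add a row as above. Each addition flattens the bottom wall, keeps a flat right or top wall flat, and adds one step to the left wall.

The result is a rigid $n\times n$ matrix with positive entries of size $n^{O(1)}$. It consists of the upright core and a *frame* of width one. After a translation, its board is

$$\ell_1=-ne,\qquad \ell_i=0\ \ (i\ge2),\qquad r_i=c,\qquad b_j=0,\qquad t_j=c+e\tag{3}$$

for positive integers $c,e$. The step is $ne$ because the row sums and the column sums have the same total.

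The construction has three further properties.

- **(R1)** At vertices on the top or bottom boundary of the core, between two core columns, $p>0$ and $q>0$.
- **(R2)** Between any two consecutive rows, some vertex has $q>0$.
- **(R3)** A core entry equals another entry only if both lie in the same band and the same core column $4k$.

## 3. Forcing the squares into place

**Parameters.** Let $\omega=n^{-C_1}$ for a sufficiently large integer constant $C_1$. Put

$$\eta=\omega^2,\qquad \tau=\frac{2\omega^3}{1-\omega^6},\qquad \nu=\frac n{n-1}.$$

Note that $\sqrt{1+\tau^2}$ is rational. The notation $\tilde O(\cdot)$ hides a factor $n^{O(1)}$ whose exponent does not depend on $C_1$, and $o(\cdot)$ refers to $n\to\infty$. Thus $\tilde O(\tau)=o(\eta)$ and $\tilde O(\eta^2)=o(\tau)$.

**The instance.** The container has side $L=n\nu+\eta c=n+\nu+\eta c$. There are two kinds of pieces.

- There are $n^2$ *cells*, one per matrix entry. A cell has side $1+\eta s_{ij}$ plus a perturbation of size $\tilde O(\tau)$, to be chosen in Section 4. Equal entries get equal perturbations.
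- There are $2n-1$ *spacers*, of side $\nu-\eta D$. The *deficit* $D$ is $0$ for $n-1$ spacers, $e$ for another $n-1$, and $ne$ for the last.

The unperturbed pieces have the following *reference packing*. Place the cells as in (1), shifted right by $\nu$. Along the left wall, stack the spacer of deficit $ne$ and then those of deficit $0$. Put the remaining spacers in a row above the cells.

We say that a line *crosses* a square if it passes through two opposite sides. The chord is then at least as long as the side, with equality only if the line is perpendicular to those sides.

**Proposition 3.** Consider any packing of the perturbed instance. After a symmetry of the container and a renaming of congruent pieces, the following hold.

1. Every cell is within $\tilde O(\tau)$ of its reference position, corner by corner, up to a common upward shift by $0$ or $\nu-\eta e$. The shift occurs when the row of spacers lies below the cells.
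2. Each row except the first has a horizontal *test line* near its middle. It crosses a spacer of side $\nu$ and then the $n$ cells of the row. Each column has a vertical test line near its middle, crossing its $n$ cells and a spacer of side $\nu-\eta e$.

We first prove a general stability lemma.

**Lemma 4.** There is a constant $C$ with the following property. Let $a_1,\dots,a_N,L_0$ be positive integers with $\sum a_i^2=L_0^2$, and let $0<\varepsilon\le(2L_0)^{-C}$. Suppose squares with sides within $\varepsilon$ of the $a_i$ are packed in $[0,L]^2$, where $|L-L_0|\le\varepsilon$. Then, corner by corner, the packing is within $1/100$ of a tiling of $[0,L_0]^2$ by axis-parallel squares with sides $a_i$ and integer corners.

*Proof.* Call a quantity *small* if it is at most $(2L_0)^{O(1)}\varepsilon$. Note that $N\le L_0^2$. The uncovered area is at most some small $\mu>0$. Put $\delta=8\mu$ and $\alpha=64N^2\delta$.

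The *tilt* of a square is the least angle between its sides and the axes. Suppose some tilt exceeds $N\alpha$. Then there is a nonempty set $\mathcal T$ of pieces whose tilts exceed, by at least $\alpha$, those of all other pieces and of the container.

For each $x$ in the horizontal projection of $\bigcup\mathcal T$, take the open vertical segment of length $\delta$ directly below the lowest point of $\bigcup\mathcal T$ at abscissa $x$. This projection has measure at least $1/2$.

Suppose the segment meets another piece or leaves the container. Then, at abscissa $x$, a side of a piece in $\mathcal T$ lies at most $\delta$ above a side of a piece outside $\mathcal T$ or of the container. There are at most $16N^2$ such pairs of sides. In each pair, either one side is vertical or the slopes differ by at least $\alpha$. So these $x$ have measure at most $16N^2\delta/\alpha=1/4$.

The remaining segments give uncovered area at least $\delta/4>\mu$, a contradiction. Hence all tilts are small, and each piece is within a small distance of an axis-parallel square of side $a_i$.

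Choose $(u,v)\in[1/4,3/4]^2$ so that the lines of the lattice $(u,v)+\mathbb Z^2$ avoid the corresponding small neighbourhoods of all parallel sides. Piece $i$ then contains an $a_i\times a_i$ block of lattice points in its interior. These blocks partition the $L_0^2$ lattice points in the container, and so they define a tiling.

Along a lattice line, the sides of the crossed pieces sum to $L$ up to a small error. Each piece is therefore within a small distance of its tile. ∎

*Proof of Proposition 3.* Scale by $n-1$ and apply Lemma 4. The packing is close to a tiling of a square of side $n^2$ by $n^2$ cells of side $n-1$ and $2n-1$ spacers of side $n$.

**Step 1: the tiling.** The equation $x(n-1)+yn=n^2$ shows that a generic horizontal line is of one of two kinds. A *mixed* line meets $n$ cells and one spacer. A *pure* line meets $n$ spacers. By the total area of the cells, the heights of the pure lines have measure $n$.

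A spacer on a mixed line has its left side at a multiple of $n-1$. The second spacer on a pure line has its left side at $n$, so it meets only pure lines. Hence the pure lines form a single horizontal strip of width $n$. There is likewise a vertical strip.

By area, the cells exactly tile the complement of the two strips. They therefore form $n$ rows and $n$ columns.

Call a spacer a *row spacer* if it meets a mixed horizontal line, and a *column spacer* if it meets a mixed vertical line. Row spacers lie in the vertical strip and column spacers in the horizontal strip, so no spacer is both. Each kind is stacked from the two ends of its strip, with boundaries at multiples of $n$. This has three consequences.

- There are at least $n-1$ column spacers. If there are exactly $n-1$, the vertical strip lies along a wall. Indeed, the total width of the columns to its left is then divisible by both $n$ and $n-1$.
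- Every row except the first and the last meets two row spacers.
- Any two adjacent columns on the same side of the vertical strip meet a common column spacer.

**Step 2: the sums.** Lines at distance at least $1/4$ from the integer grid cross the actual pieces corresponding to the tiles they meet. Since $\tilde O(\tau)=o(\eta)$ and the entries are integers, the entries in a row or column sum to at most $c+D$. Here $D$ is the least deficit among the spacers that the row or column meets. All entries together sum to $nc+ne$.

After a reflection in a diagonal, the spacer of deficit $ne$ is not a column spacer. Every column sum is then at most $c+e$. So equality holds, and all column spacers have deficit $e$. They must be all $n-1$ spacers of this deficit. Hence the vertical strip lies along a wall, which we take to be the left wall.

Every row now has sum at most $c$, unless it meets only the spacer of deficit $ne$. At most one row does so, and it is the first or the last. The total shows that such a row exists and that all these bounds are attained. Reflect so that it is the first row. The entries now form a filling of the board (3).

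**Step 3: validity.** Return to the original scale. Each cell and each column spacer is crossed by two parallel lines, $\Omega(1/n)$ apart, along which the sides of the crossed pieces sum to $L-\tilde O(\tau)$. For a cell, such lines exist in both directions.

On such a line, the point where it enters each piece is determined up to $\tilde O(\tau)$. So these pieces have tilt $\tilde O(\tau)$. The cells are within $\tilde O(\tau)$ of the positions (1) for this filling, shifted to make room for the spacers.

At a vertex off the horizontal strip, $pq<0$ would produce an overlap. At a vertex on the strip, a common column spacer gives $\eta q=\tilde O(\tau)$, so $q=0$. The filling is therefore valid, and by rigidity it is the intended one.

By (R2), the horizontal strip lies at the top or the bottom. Both assertions follow. ∎

## 4. Sliding rows and tilted squares

From now on, indices refer to the core. Column $j$ is *active* if $j\equiv0\pmod4$, a *filler* column if $j\equiv2\pmod 4$, and a *guide* column if $j$ is odd. We use the same words for cells. The active column $4k$ is *positive* if $k\le K/2$ and *negative* otherwise.

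The *block* $(I,k)$ consists of the fifteen cells of band $I$ in columns $4k-1,4k,4k+1$. Its five active cells have a common side $a$.

In some blocks with $I<m$ we designate one active cell as a *rotor*. It is at level $\iota=2$ in a positive column and at level $\iota=4$ in a negative column. Each rotor is *ordinary* or *special*, and special rotors occur only in positive columns. In a positive block we use the following names.

| level | left guide | active | right guide |
|---|---|---|---|
| 5 | · | · | · |
| 4 | · | U | · |
| 3 | NW | N | NE |
| 2 | · | rotor | · |
| 1 | SW | S | · |

Negative blocks are treated as images of positive blocks under a half turn.

Let $P$ be the upper right corner of SW and $P'$ the lower left corner of NE. Since $q>0$, in the reference packing $P$ touches the rotor's left side near the bottom, and $P'$ touches its right side near the top. Moving NE to the left forces the rotor to tilt, and it then needs more height.

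### 4.1 The functions of a rotor

Fix a rotor at position $(i,j)$ in block $(I,k)$. Put

$$\lambda=1+10\Lambda^3I\eta,\qquad \mu=1-B(k,\iota)\eta,\qquad Q=q_{i-1,j-1}+q_{ij}\ge2.$$

The number $\lambda$ depends only on the band, and $\mu$ only on the column. By (2), $\lambda\mu=1-\eta Q+\tilde O(\eta^2)$. The reference height difference between $P'$ and $P$ is therefore

$$d_0=a-\eta Q=a\lambda\mu+o(\tau).$$

Write $\sigma(t)=\sqrt{1+t^2}$ and $\kappa=(1-\tau)/\sigma(\tau)^3$. We will change the height difference to

$$d=\frac{a\tau}{\sigma(\tau)}+\begin{cases}a\lambda\mu&\text{for an ordinary rotor,}\\ a\lambda\mu(1-4\tau)&\text{for a special rotor.}\end{cases}$$

In both cases $d-d_0=O(\tau)$.

Suppose the rotor's bottom side has slope $t$. The horizontal distance from its left side at the height of $P$ to its right side at the height of $P'$ is

$$w(t)=a\sigma(t)-dt.$$

The height of its upper right corner above its lower left corner is

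$$h(t)=a(1+t)/\sigma(t).$$

Near $0$, the function $w$ decreases and $h$ increases. Define $T(x)$ near $\tau$ by $w(T(x))=w(\tau)+\lambda x$.

For an **ordinary** rotor, put $\zeta=w(\tau)=a-\tau+o(\tau)$ and

$$F(x)=-\frac\mu\kappa\big(h(T(x))-h(\tau)\big).$$

For a **special** rotor, put $g=\eta q_{i-1,j-1}$ and

$$\zeta=a(1-4\tau)(\kappa+2\lambda\mu\tau)-\frac{a\tau}{\sigma(\tau)}+2g\tau=a-4\tau+o(\tau),$$

$$G(t,\xi)=a\sigma(t)+\xi t-gt^2,\qquad H(x,z)=-\frac\mu\kappa\big(G(T(x),\zeta+\lambda z)-G(\tau,\zeta)\big).$$

If the rotor's lower left corner has height $0$ and its left side passes through $(0,g)$, then $G(t,\xi)$ is the height of its top side at abscissa $\xi$.

**Lemma 5.** For arguments of absolute value at most $\tau/2$, the following hold.

1. $F$ is increasing, and $F(x)=x-\beta x^2+O(|x|^3)$ with $\eta/2\le\beta=o(1)$.
2. $H$ increases in $x$ and decreases in $z$. With $\chi=\lambda\mu\tau/\kappa=o(1)$,
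$$H(x,z)=x+\chi(2x-z)-(1+o(1))x^2+(1+o(1))xz+O(|x|^3+|z|^3).$$

The Taylor coefficients of order at most two are computable from the position of the block. They are rational, with numerators and denominators of size $\omega^{-O(1)}$.

*Proof.* The numbers $a,d,\lambda,\mu,\kappa,\zeta$ are all $1+o(1)$, so the remainders are uniform. Monotonicity follows from $T'<0$, $T>0$, $h'>0$ and $G_t>0$. Also $T''=-(w''/w')T'^2$.

For an ordinary rotor, at $t=\tau$ we have

$$w'=-a\lambda\mu,\qquad w''=a/\sigma(\tau)^3,\qquad h'=a\kappa,\qquad h''/h'=-1+O(\tau).$$

Hence $T'(0)=-1/(a\mu)$ and $F'(0)=1$, and

$$F''(0)=-\frac1{a\mu}\Big(\frac{h''}{h'}-\frac{w''}{w'}\Big)=-\frac{\eta Q+O(\tau)}{a\mu}.$$

For a special rotor, $T'(0)=-1/(a\mu(1-4\tau))$. The choice of $\zeta$ gives $G_t(\tau,\zeta)=a(1-4\tau)(\kappa+2\lambda\mu\tau)$. Thus $H_x=1+2\chi$ and $H_z=-\chi$ at the origin.

There, each of $-T'$, $T''$, $G_t$, $G_{tt}$ and $G_{t\xi}$ is $1+o(1)$. This gives $H_{xx}=-2+o(1)$, $H_{xz}=1+o(1)$ and $H_{zz}=0$.

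Finally, the coefficients are fixed rational functions of $\omega$ and of boundedly many integers of size $n^{O(1)}$. ∎

### 4.2 Clause systems

Let $0<\rho\le\omega^6$. A *clause system* has a variable $x_I$ for each band $I<m$. It has one clause for each active column, with one term for each rotor in that column:

$$\sum_I F(x_I)\ge\delta_k\quad\text{(positive column)},\qquad \sum_I F(-x_I)\ge\delta_k\quad\text{(negative column)}.$$

Here $|\delta_k|\le\rho$, and **each occurrence of $F$ denotes the function of its own rotor**. Unused columns have the clause $0\ge0$.

There is one exception. Some bands, lying below all the others, may be *special*. A special band $I$ has a second variable $z_I$ and exactly three rotors, of which only the middle one is special. From left to right, their clauses are

$$F(z_I)+F(x)+F(x')\ge0,\qquad H(x_I,z_I)+F(x)+F(x'')\ge0,\qquad F(-x_I)+F(-x)\ge0.\tag{4}$$

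Here $x,x',x''$ are distinct variables of non-special bands. There are no other special rotors.

**Proposition 6.** Given a clause system, we can choose the perturbations so that the following hold.

- **(a)** If the system has a solution with all values in $[-\rho/2,\rho/2]$, then a packing exists.
- **(b)** If a packing exists, then the system has a solution with all values in $[-10\rho,10\rho]$.

### 4.3 The perturbations

**Guide cells.** In each block with a rotor, add $d-d_0$ to the side of the right guide cell at level 1, and subtract the same amount at level 5. When each guide column is stacked without gaps, its total height is unchanged. The two corners touching the rotor now differ in height by $d$.

**Active cells.** The *excess* of a rotor is $h(\tau)-a$ if it is ordinary and $G(\tau,\zeta)-a$ if it is special. Shrink the five cells of column $4k$ in band $m$ equally, by a total of

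$$\sum(\text{excesses in this column})-\frac\kappa\mu\,\delta_k.\tag{5}$$

**Base abscissae.** In each block, measure abscissae from the reference left side of its active cells. The table prescribes two abscissae for each level: the right side of the left guide, and the left side of the right guide. An active cell other than a rotor starts where the left guide ends.

| level | no rotor | positive block with rotor |
|---|---|---|
| 5 | $5\tau,\ a+5\tau$ | $5\tau,\ a+5\tau$ |
| 4 | $4\tau,\ a+4\tau$ | $4\tau,\ a+4\tau$ |
| 3 | $3\tau,\ a+3\tau$ | $\zeta-a,\ w(\tau)$ |
| 2 | $2\tau,\ a+2\tau$ | $-5\tau,\ a+5\tau$ |
| 1 | $\tau,\ a+\tau$ | $0,\ a$ |

For a negative block with a rotor, apply the half turn $x\mapsto a-x$, $\iota\mapsto6-\iota$ to the last column of the table. In band $m$, the letter $a$ means the shrunken side. The first and last columns of the core keep their reference positions.

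**Filler cells.** Give each filler the side that exactly spans the distance between its two neighbouring guides. Then make two changes.

- At level 3 of each band, shrink the first and the last filler by $\rho$.
- Shrink all fillers in band $m$ by a sufficiently large integer constant times $n\tau$, so that no filler column is taller than it was in the reference packing.

All perturbations are $O(n\tau)$. By (R3), equal entries get equal perturbations, so Proposition 3 applies.

In bands $I<m$, the base layout has horizontal slack only in three kinds of places: at rotors, at the two shortened fillers, and between N and NE at a special rotor. The last of these gaps is $3\tau+o(\tau)$.

### 4.4 Proof of Proposition 6(a)

Keep the frame and the spacers in their reference positions. Put the core cells at their base abscissae, with the two shortened fillers of each band pushed outwards.

At level 3 of band $I<m$, shift everything between these two fillers to the right by $\lambda x_I$. In a special band, use the shift $\lambda z_I$ instead for the cells up to and including the cell N of the special rotor.

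Give each rotor the slope $T(x)$, where $x$ is the first argument of its term. Stack each column from the bottom, as follows.

- A rotor's lowest corner is level with the top of the cell below it.
- Its left and right sides pass through the corners of its south-west and north-east neighbours. The definition of $T$ makes this possible.
- The next cell starts $h(T(x))$ above the rotor's lowest corner. For a special rotor, it starts $G(T(x),\zeta+\lambda z)$ above that corner.

Each rotor thus uses the height $a$, plus its excess, minus $\kappa/\mu$ times its term. By (5), the clause says exactly that the column fits.

We now check for overlaps. All cells have moved by $\tilde O(\tau)=o(\eta)$, so only neighbouring cells can overlap, and every separation by a margin $\eta$ persists. The first and last core columns have not moved. By (R1) and the signs of $p$ and $q$ in the core, the only diagonal pairs left to check are south-west/north-east pairs within a block.

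If such a pair contains no rotor, the table separates it horizontally, with margin at least $\tau-o(\tau)$. Neighbours in a row or column are separated by construction if neither is a rotor.

It remains to consider a rotor, say in a positive block. Its abscissae lie in $[-\tau-o(\tau),\,a+o(\tau)]$, so it avoids its neighbours in the row. Its slope is positive, so the lines through its left and right sides separate it from SW and NE. Horizontal lines separate it from S and, if it is ordinary, from N.

A special rotor is the lowest rotor in its column, so $P$ lies exactly $g$ above its lowest corner. The lower right corner of N therefore lies on the line through the rotor's top side. This line separates the two squares. ∎

### 4.5 Proof of Proposition 6(b)

Normalize the packing by Proposition 3.

**Pinned cells.** Along the test line of a guide column, the sides sum to exactly $L$. So guide cells are axis-parallel and stacked without gaps. Likewise, the cells at levels 1 and 5 of bands $I<m$ are axis-parallel and have their base abscissae.

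**Reading off the variables.** The *displacement* of a guide cell is its abscissa minus its base abscissa. Consider the test line of a row. It shows that the first guide has displacement at least $0$ and the last at most $0$. From one guide to the next, the displacement drops by at most the slack between them in the base layout.

At level 3 of a non-special band, the displacements of the guides between the shortened fillers are therefore nondecreasing and lie in $[-\rho,\rho]$. Let $\lambda x_I$ be the displacement of the guide just right of the last positive column. Then $|x_I|\le2\rho$.

In a special band, let $\lambda z_I$ and $\lambda x_I$ be the displacements of the cells NW and NE of the special rotor. Then $\lambda z_I\ge-\rho$ and $\lambda x_I\le\rho$. We truncate these two values.

- If $z_I>10\rho$, replace it by $10\rho$. The first clause of (4) then holds automatically.
- If $x_I<-10\rho$, replace it by $-10\rho$. The third clause of (4) then holds automatically.

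Consider a rotor in any remaining clause, with term $F(x)$ or $H(x,z)$. If its column is negative, apply a half turn. The monotonicity of the displacements gives three facts.

- NE has displacement at most $\lambda x$.
- NW has displacement at least $-\rho$ if the rotor is ordinary, and at least $\lambda z$ if it is special.
- The left guide at level 4 has displacement at least $0$, since there is no slack to its left.

Use the abscissae of the table. Let $y_1$ be the height of the top of S, and let $y_5$ be the height of the bottom of the active cell at level 5. Let $x_0$ be the abscissa of the right side of NW.

**The rotor must tilt.** Let the rotor have slope $t=\tilde O(\tau)$, lower left corner $A$ and upper right corner $A'$. By Proposition 3, $P$ is at least $\eta/2$ higher than $A$, and $P'$ is at least $\eta/2$ lower than $A'$.

Let $u$ be the abscissa of the rotor's left side at the height of $P$. Since the rotor avoids SW and NE,

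$$u\ge0,\qquad u+w(t)\le P'_x\le w(\tau)+\lambda x=w(T(x)).\tag{6}$$

Thus $t\ge T(x)\ge\tau/2$. Hence $A_x=u+t(P_y-A_y)>0$. So $A$ lies over S, and $A_y\ge y_1$.

The cells N and U may themselves rotate. The next claim shows that this does not help.

> **Claim.** Let $Z$ be a point on the rotor's top side with $Z_x=a+o(1)$ and $Z_x\le x_0+a$. Then $Z_y\le y_5-2a$.

*Proof.* Neighbours in a row share all but $\tilde O(\eta)$ of their height ranges, and all tilts are $\tilde O(\tau)$. The left guide at level 4 therefore forces the whole right side of U to have abscissa at least $a+4\tau-o(\tau)$. Similarly, NE forces the right side of N to have abscissa at most $a-\tau+o(\tau)$.

So the vertical lines through N's upper right corner and through the midpoint of N's top side both cross U and the cell above U. These two points thus have height at most $y_5-a$. Also, N's upper left corner and the midpoint of its left side lie in the height range of NW. Their abscissae are thus at least $x_0$.

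Let $V$ be the lower right corner of N, and let $\varphi$ be the counterclockwise rotation angle of N.

*Case $\varphi\ge0$.* The bounds on the two upper corners give

$$V_x\ge x_0+a(\cos\varphi+\sin\varphi)\ge x_0+a,\qquad V_y\le y_5-a-a\cos\varphi.$$

The point $Z$ is on or below N's bottom side. Therefore

$$Z_y\le y_5-a-a\cos\varphi-a(\cos\varphi+\sin\varphi-1)\tan\varphi=y_5-2a-a(\sec\varphi-1)(1-\sin\varphi).$$

This is at most $y_5-2a$.

*Case $\varphi=-\psi<0$.* The bounds on the two midpoints give

$$V_x\ge x_0+a\cos\psi-\tfrac a2\sin\psi\ge x_0+a-a\psi,$$

$$V_y\le y_5-a-a\cos\psi-\tfrac a2\sin\psi\le y_5-2a-a\psi/4.$$

If $Z_x\ge V_x$, then $V$ is on or above the rotor's top side, so $Z_y\le V_y+ta\psi$. Otherwise $Z$ is on or below N's bottom side, so $Z_y\le V_y+(V_x-Z_x)\tan\psi$. In both cases $Z_y\le V_y+o(1)\psi\le y_5-2a$. ∎

**Ordinary rotors.** By (6), and since $\rho=o(\eta\tau)$,

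$$A'_x\le w(\tau)+\lambda x-\eta\tau/4<w(\tau)-\rho\le x_0+a.$$

The Claim applies to $A'$ and gives

$$y_5-y_1\ge2a+h(t)\ge2a+h(T(x)).\tag{7}$$

**Special rotors.** Measure heights from the reference top of S, so that $P=(0,g)$. The cell S and all cells below it are unperturbed, so the column's test line gives $y_1\ge0$. Put $\xi=\zeta+\lambda z\le x_0+a$. We show that

$$y_5\ge2a+G(T(x),\xi).\tag{8}$$

Suppose first that $A'_x<\xi$. Since $A'_x\ge a(1-t)/\sigma(t)$ and $\xi=a-4\tau+o(\tau)$, we have $t\ge3\tau$. The Claim, applied to $A'$, gives $y_5-2a\ge h(3\tau)$. This exceeds $G(T(x),\xi)=a+\tau+o(\tau)$.

Otherwise apply the Claim to the point of the top side with abscissa $\xi$. Its height is

$$A_y+a\sigma(t)+t(\xi-A_x)=A_y(1+t^2)+G(t,\xi)-tu.$$

Here $A_y\ge0$. By (6), $u\le2(t-T(x))$, while $G(t,\xi)-G(T(x),\xi)\ge(t-T(x))/2$. So the height is at least $G(T(x),\xi)$. This proves (8).

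**The clause.** Add up lengths along the test line of the column. For an ordinary rotor, use (7) for levels 2 to 4 of its block. For a special rotor, use (8) for everything below level 5 of its block; no other rotor lies there. Every other piece contributes at least its side. The total is at most $L$, and by (5) this inequality is the clause. ∎

## 5. Encoding ∃ℝ in clause systems

We allocate bands and columns in the order in which they are needed, reserving the lowest bands for the special ones. By Lemma 5, the coefficients of a term are known as soon as its block is allocated. They depend neither on later clauses nor on $\rho$.

We take $\rho=\omega^{C_2}$, where the integer constant $C_2\ge6$ is large compared with all exponents in the bounds $\omega^{-O(1)}$ below. Then every argument of $F$ and $H$ stays in the range of Lemma 5.

### 5.1 Signals

Some variables are designated as *main variables*. They range over $[-10\rho,10\rho]$. Let $f$ be a function of them. A *signal for $f$* is a variable $u$, together with clauses and auxiliary variables, such that:

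- every solution of these clauses in $[-10\rho,10\rho]$ has $u\le f$;
- for all values of the main variables, the clauses can be satisfied with equality and with $u=f$. The auxiliary values are then at most $\omega^{-O(1)}$ times the largest main value, in absolute value.

A main variable is a signal for itself. We obtain further signals as follows. In each case both properties follow from the monotonicity and the expansions in Lemma 5.

**Negation.** For a main variable $x$, take a fresh $u$ and add the clause $F(-x)+F(-u)\ge0$. Then $u$ is a signal for $-x-(\beta_1+\beta_2)x^2+O(|x|^3)$, where $\beta_1,\beta_2$ belong to the two terms.

**Reading off a sum of terms.** Let $\Phi$ be a sum of terms of a positive clause. Suppose the earlier clauses imply $\Phi\le\phi$, where $\phi$ is a function of the main variables, with equality when those clauses are tight. Take fresh $u',u$ and add

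$$\Phi+F(u')\ge0,\qquad F(-u')+F(-u)\ge0.$$

Then $u$ is a signal for $\phi+O(\phi^2)$.

**Copies, sums and multiples.** Let $u_1,u_2$ be distinct variables that are signals for $f_1,f_2$. Reading off $F(u_1)$ gives a fresh signal for $f_1+O(f_1^2)$, which we call a *copy*. Reading off $F(u_1)+F(u_2)$ gives a signal for $f_1+f_2+O(f_1^2+f_2^2)$.

Adding a signal to its copy doubles it. So for a positive integer $M=\omega^{-O(1)}$, binary expansion gives a signal for $Mf+O(M^2f^2)$ with $O(\log M)$ clauses. The error bound holds because the step from $M'$ to $2M'$ or $2M'+1$ doubles the old error and adds $O(M'^2f^2)$.

**Negative squares.** Let $u$ be the negation of a main variable $x$. Reading off $F(x)+F(u)$ gives a signal for $-\beta x^2+O(|x|^3)$. Here $\beta\ge2\eta$ is a sum of four coefficients from Lemma 5(1).

**Positive squares.** Let $x'$ be a copy of a main variable $x$, and take a fresh special band $I$. The first and third clauses of (4) give

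$$z_I\ge-2x+O(x^2),\qquad x_I\le-x-o(1)x^2+O(|x|^3).$$

Read off $H(x_I,z_I)+F(x)$. This supplies the second clause of (4), with $x''=u'$.

At the two bounds, the linear terms cancel exactly, and $-x_I^2+x_Iz_I=x^2+O(|x|^3)$. The other quadratic contributions have coefficients $o(1)$. We obtain a signal for $\beta x^2+O(|x|^3)$ with $\beta=1+o(1)$.

For both kinds of squares, $\beta$ is a known positive rational with numerator and denominator $\omega^{-O(1)}$.

**Lemma 7.** Let $y$ and $x_1,x_2,\dots$ be boundedly many main variables. Let the $\alpha_i$ be bounded integers, and let $|\delta|\le\rho$. With $O(\log n)$ clauses and auxiliary variables, we can impose a constraint of either form

$$\sum\alpha_ix_i+E\ge\delta,\qquad |E|\le\Gamma\sum x_i^2,\tag{L}$$

$$\pm y+\sum\alpha_ix_i^2+E\ge0,\qquad |E|\le\Gamma\Big(y^2+\sum|x_i|^3\Big).\tag{Q}$$

Here $E$ is a function of the variables shown, and $\Gamma=\omega^{-O(1)}$.

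More precisely, every solution of the clauses in $[-10\rho,10\rho]$ satisfies the constraint. Conversely, if the constraint holds, the clauses can be satisfied with auxiliary values at most $\omega^{-O(1)}$ times the largest main value, in absolute value.

*Proof.* For (L), build a signal $u$ for the sum from negations, copies and additions. Then add the clause $F(u)\ge\delta$.

For (Q), build for each $i$ a square signal with the sign of $\alpha_i$. Let $\beta_i$ be the absolute value of its coefficient, and let $\Pi$ be the product of the numerators of the $\beta_i$. Multiply the $i$-th signal by the integer $\Pi|\alpha_i|/\beta_i$, and multiply a signal for $\pm y$ by $\Pi$. Let $u$ be a signal for the sum of the results, and add the clause $F(u)\ge0$. Dividing by $\Pi$ gives (Q). ∎

By the choice of $C_2$, we have $\Gamma\rho=o(1)$. We write these constraints with the sign $\gtrsim$ and omit $E$.

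### 5.2 The source problem

Take an instance of ETR-INV, and introduce $v_0=1$. Replace each equation $xy=1$ by $s=x+y$ and $s^2-x^2-y^2-2v_0^2=0$, with a new variable $s$. Homogenize the other equations and the range conditions using $v_0$. Split each equation into two inequalities, and add $0\le v_i\le4v_0$ for every variable.

We obtain an equivalent list of inequalities $f(v)\ge0$. Each $f$ is a linear form or a diagonal quadratic form, with at most four terms and integer coefficients in $[-4,4]$. Let $N$ bound the number of variables and the number of forms. We may assume that $N$ is large.

Apply Fact B to the minimum of $u$ on the set

$$\{(v,u):\ v_0=1,\ \ -1\le v_i\le5,\ \ 0\le u\le400,\ \ f(v)+u\ge0\text{ for all }f\}.$$

This gives an integer $R=O(N)$ with the following property.

> $(\ast)$ If some $v$ with $v_0=1$ and all $v_i\in[-1,5]$ has $f(v)\ge-2^{-2^R}$ for all $f$, then the instance is satisfiable.

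### 5.3 Tiny numbers

For each $j\in\{4,6,10\}$, take a separate chain of main variables $y_0,\dots,y_R$ and impose

$$y_0\gtrsim\rho^j,\qquad -y_0\gtrsim-3\rho^j,\qquad y_{i+1}-y_i^2\gtrsim0,\qquad -y_{i+1}+3y_i^2\gtrsim0.$$

Since $\Gamma\rho=o(1)$, the values $y_0=2\rho^j$ and $y_{i+1}=2y_i^2$ satisfy these constraints.

Conversely, every solution in $[-10\rho,10\rho]$ has $\rho^j/2\le y_0\le4\rho^j$ and $y_i^2/2\le y_{i+1}\le4y_i^2$. With $\vartheta=\rho^{2^R}$, this gives

$$\vartheta^{j+0.1}\le(\rho^j/4)^{2^R}\le y_R\le(16\rho^j)^{2^R}\le\vartheta^{j-0.1}.$$

Call the last variables of the three chains $\varepsilon,\varepsilon_1,\varepsilon_2$, for $j=4,6,10$ respectively. In every such solution,

$$\Gamma\varepsilon^2=o(\varepsilon_1),\qquad \Gamma\varepsilon^3=o(\varepsilon_2),\qquad \varepsilon_1=o(\vartheta\varepsilon),\qquad \varepsilon_2=o(\vartheta\varepsilon^2).\tag{9}$$

### 5.4 Proof of Theorem 1

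Take a main variable $V_i$ for each $v_i$, with $V_0=\varepsilon$. For each linear form $f$, impose $f(V)+\varepsilon_1\gtrsim0$. For each quadratic form $f$, impose $f(V)+\varepsilon_2\gtrsim0$.

In total we use $O(N\log n)$ variables and clauses. It therefore suffices to choose $m=\Theta(N^2)$, with $m\equiv3\pmod4$, at the start. Proposition 6 turns the clause system into a packing instance.

**A solution gives a packing.** Let $v$ satisfy all the inequalities $f(v)\ge0$. Give the chains the values above, and put $V=\varepsilon v$. By (9), the errors in the linear constraints are $o(\varepsilon_1)$, and those in the quadratic constraints are $o(\varepsilon_2)$. So all constraints hold.

All main values are $O(\rho^4)$, so all values lie in $[-\rho/2,\rho/2]$. Proposition 6(a) gives a packing.

**A packing gives a solution.** Proposition 6(b) gives a solution of the clause system in $[-10\rho,10\rho]$. In the two constraints coming from $0\le v_i\le4v_0$, the error is $o(|V_i|+\varepsilon)$. Hence $-\varepsilon\le V_i\le5\varepsilon$.

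By (9), each linear form now has $f(V)\ge-2\varepsilon_1$, and each quadratic form has $f(V)\ge-2\varepsilon_2$. So $v=V/\varepsilon$ satisfies $f(v)\ge-\vartheta\ge-2^{-2^R}$ for all $f$. By $(\ast)$, the ETR-INV instance is satisfiable.

**Size of the numbers.** The construction takes polynomial time. Only six clauses have $\delta_k\ne0$, so the divisions by $\mu$ in (5) introduce only six denominators, each of size $n^{O(1)}$. All other denominators divide a fixed power of $n(n^{6C_1}-1)(n^{6C_1}+1)$.

Thus all sides have a common denominator of size $n^{O(1)}$. After scaling, they are polynomially bounded integers.

There are $n^2+2n-1$ pieces. Before scaling, each has side $1+O(1/n)$. This gives the claimed bound on the ratio of the sides. ∎

The proof uses both rotation and small differences in size. It does not settle the packing of disks, of triangles, or of exactly congruent squares.

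## References

1. M. Abrahamsen, A. Adamaszek, T. Miltzow. The art gallery problem is ∃ℝ-complete. *J. ACM* 69(1), Article 4, 2022.
2. M. Abrahamsen, T. Miltzow, N. Seiferth. Framework for ∃ℝ-completeness of two-dimensional packing problems. *TheoretiCS* 3, Article 11, 2024. arXiv:2004.07558.
3. M. Abrahamsen, J. Stade. Hardness of packing, covering and partitioning simple polygons with unit squares. *FOCS* 2024. arXiv:2404.09835.
4. E. Friedman. Packing unit squares in squares: a survey and new results. *Electron. J. Combin.*, Dynamic Survey DS7, 2009.
5. G. Jeronimo, D. Perrucci, E. Tsigaridas. On the minimum of a polynomial function on a basic closed semialgebraic set and applications. *SIAM J. Optim.* 23, 2013. arXiv:1112.0544.
6. T. Kamata, K. Oka, Y. Uno. The complexity of connecting polygons. arXiv:2612.05360, 2026.
7. J. Y.-T. Leung, T. W. Tam, C. S. Wong, G. H. Young, F. Y. L. Chin. Packing squares into a square. *J. Parallel Distrib. Comput.* 10, 1990.
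8. T. Miltzow, R. F. Schmiermann. On classifying continuous constraint satisfaction problems. *TheoretiCS* 3, Article 10, 2024. arXiv:2106.02397.
9. M. Schaefer, J. Cardinal, T. Miltzow. The existential theory of the reals as a complexity class: a compendium. arXiv:2407.18006, 2024.
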